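\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{opques}[thm]{Open Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\calI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}\par\smallskip}

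\title[Strong summability at the critical index]
{Endpoint strong summability of multiple Fourier series at the critical index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\ge2$, and let $\calR_t^\lambda f$ denote the Bochner--Riesz means of the
Fourier series of a function $f$ on $\T^d$. We show that for every
$f\in L^1(\T^d)$ and every $A>0$,
\[
 \lim_{T\to\infty}\frac1T\int_0^T
 \Bigl(e^{A|\calR_t^{(d-1)/2}f(x)-f(x)|}-1\Bigr)\,dt=0
 \qquad\text{for almost every }x.
\]
This extends the theorems of Marcinkiewicz, Zygmund and Rodin to all dimensions,
and answers a question of Lu. For $f\in L^p(\T^d)$, $1<p<2$, we prove strong
summability at the critical index with the optimal exponent $p'$, the case left
open by Kim and Seeger. Both proofs rest on local supremum estimates for
superpositions of spherical waves, modelled on an estimate of Hu for wave packets.
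\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$, $\T^d=\R^d/\Z^d$ and $e(s)=e^{2\pi is}$. The Bochner--Riesz means of
$f\in L^1(\T^d)$ are
\[
 \calR_t^\lambda f(x)=\sum_{k\in\Z^d,\ |k|<t}
 \Bigl(1-\frac{|k|^2}{t^2}\Bigr)^\lambda\widehat f(k)\,e(k\cdot x),\qquad t>0,
\]
and the critical index for $L^p$, $1\le p<2$, is
\begin{equation}\label{eq:critical}
 \lambda(p)=d\Bigl(\frac1p-\frac12\Bigr)-\frac12 .
\end{equation}
We measure a function $u$ of the variable $t\in(0,\infty)$ by
\begin{align*}
 \calN_q(u)&=\sup_{T>0}\Bigl(\frac1T\int_0^T|u(t)|^q\,dt\Bigr)^{1/q},
 \qquad 1\le q<\infty,\\
 \calN_*(u)&=\calN_1(u)+\sup_{J}\frac1{|J|^2}\int_J\int_J|u(t)-u(t')|\,dt\,dt',
\end{align*}
where $J$ runs over the bounded subintervals of $(0,\infty)$. The last supremum is
the BMO seminorm of $u$. This paper proves two theorems.

\begin{thm}\label{thm:one}
Let $\lambda=\lambda(1)=(d-1)/2$ and $f\in L^1(\T^d)$. Then
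\begin{equation}\label{eq:one-max}
 \bigl|\{x\in\T^d:\calN_*(\calR^\lambda_\bullet f(x))>\alpha\}\bigr|
 \lesssim_d\alpha^{-1}\norm{f}_1,\qquad\alpha>0.
\end{equation}
Moreover, for almost every $x$ and every $A>0$,
\begin{equation}\label{eq:one-conv}
 \lim_{T\to\infty}\frac1T\int_0^T
 \Bigl(e^{A|\calR_t^\lambda f(x)-f(x)|}-1\Bigr)\,dt=0.
\end{equation}
\end{thm}

\begin{thm}\label{thm:p}
Let $1<p<2$, $p'=p/(p-1)$, $\lambda=\lambda(p)$ and $f\in L^p(\T^d)$. Then
\begin{equation}\label{eq:p-max}
 \bigl|\{x\in\T^d:\calN_{p'}(\calR^\lambda_\bullet f(x))>\alpha\}\bigr|
 \lesssim_{d,p}\alpha^{-p}\norm{f}_p^p,\qquad\alpha>0.
\end{equation}
Moreover, for almost every $x$,
\begin{equation}\label{eq:p-conv}
 \lim_{T\to\infty}\frac1T\int_0^T|\calR_t^\lambda f(x)-f(x)|^{p'}\,dt=0.
\end{equation}
\end{thm}

The means of order $(d-1)/2$ behave in many respects like the partial sums of a
Fourier series in one variable. They converge in measure for every integrable
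function, by the weak-type theorem of Christ~\cite{Christ}. They may nevertheless
diverge almost everywhere, as Stein~\cite{Stein61} showed in analogy with
Kolmogorov's example. The classical substitute for pointwise convergence is
\emph{strong summability}: one says that $u(t)$ converges $q$-strongly to $a$ if
$T^{-1}\int_0^T|u(t)-a|^q\,dt\to0$. The earlier results closest to ours are these.

\begin{itemize}
\item For $d=1$ and $f\in L^1(\T)$, the partial sums converge $q$-strongly to $f$
almost everywhere. This is due to Marcinkiewicz~\cite{Marcinkiewicz} for $q=2$
and to Zygmund~\cite{Zygmund} for all $q<\infty$.

\item Rodin~\cite{Rodin} strengthened this to exponential summability, by
estimating the BMO norm of the sequence of partial sums.
Karagulyan~\cite{Karagulyan} showed that no faster growth is admissible when $d=1$.

\item For $d\ge2$ and $1<p\le2$, Stein~\cite{Stein58} obtained $2$-strong
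convergence almost everywhere for $f\in L^p(\T^d)$ and $\lambda>\lambda(p)$.

\item Kim and Seeger~\cite{KS} reached the critical index. For $\lambda=\lambda(1)$
they proved $q$-strong convergence for all $q<\infty$, provided that $f$ lies in
the Hardy space $h^1(\T^d)$. For $1<p<2$ and $\lambda=\lambda(p)$ they proved it
for $f\in L^p(\T^d)$ and $q<p'$, and showed that it can fail for $q>p'$.
\end{itemize}

Three endpoint cases remained. The first was posed by Lu~\cite{Lu}, and all three
appear among the open problems at the end of~\cite{KS}.

\begin{opques}\label{ques}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] Do the means $\calR_t^{\lambda(1)}f$ converge $q$-strongly almost
everywhere for every $f\in L^1(\T^d)$?
\item[(ii)] Does Rodin's exponential theorem hold for these means, at least for
$f\in h^1(\T^d)$?
\item[(iii)] If $1<p<2$ and $f\in L^p(\T^d)$, do the means
$\calR_t^{\lambda(p)}f$ converge $p'$-strongly almost everywhere?
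\end{enumerate}
\end{opques}

We know of no earlier answer to any of these. Theorem~\ref{thm:one} settles (ii)
for all of $L^1(\T^d)$. It also settles (i) for every $q<\infty$, because
$s^q\lesssim_qe^s-1$ for $s\ge0$ and $q\ge1$. Theorem~\ref{thm:p} settles (iii).
Together with the examples in~\cite{KS}, it shows that $q$-strong convergence holds
almost everywhere on all of $L^p(\T^d)$ at the index $\lambda(p)$ exactly when
$q\le p'$.

Our method comes from Hu's proof~\cite{Hu} of the weak $L^{2/3}$ bound for the
bilinear Hilbert transform, a bound also obtained by Di Plinio~\cite{DP}. Hu writes
the quantity to be estimated as a pairing of $f$ with a sum $\Psi$ of wave packets.
He then bounds
\begin{equation}\label{eq:hu}
 \sum_H|H|\,\norm{\Psi}_{L^\infty(H)},
\end{equation}
where $H$ runs over the Whitney intervals of a level set of the maximal function of
$f$. Interpolation with an $L^2$ bound controls $\Psi$ in $L^{p'}(H)$ with no loss
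in the exponent.

Here $\Psi$ is a superposition of spherical waves $e(t|x-y|)$, and we prove two
estimates of the type \eqref{eq:hu} for it. Proposition~\ref{prop:local} gives a
bound which is independent of the range of $t$. No frequency decomposition of $f$
is then needed, and this is how we avoid the Hardy space.
Proposition~\ref{prop:directional} treats waves restricted to narrow cones, and its
interpolation with $L^2$ produces exactly the exponent $p'$. At that exponent the
sum over the spatial scales still diverges logarithmically. We gain a small power
from the curvature of the sphere when the cones are added up.
Figure~\ref{fig} shows how the pieces fit.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[font=\footnotesize,
 box/.style={draw,rounded corners=3pt,align=center,text width=4.1cm,inner sep=4pt}]
\node[box] (a) at (-5,0) {Local suprema on Whitney cubes\\Proposition~\ref{prop:local}};
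\node[box] (b) at (0,0) {Local suprema for cones\\Proposition~\ref{prop:directional}};
\node[box] (c) at (5,0) {Gain from curvature\\Lemma~\ref{lem:curvature}};
\node[box] (d) at (-5,-1.6) {Model estimate, $p=1$\\Proposition~\ref{prop:model-one}};
\node[box] (e) at (2.5,-1.6) {Model estimate, $1<p<2$\\Proposition~\ref{prop:model-p}};
\node[box] (f) at (-1.25,-3.2) {Maximal inequality on $\R^d$\\Proposition~\ref{prop:euclid}};
\node[box] (g) at (5,-3.2) {Theorems~\ref{thm:one} and~\ref{thm:p}};
\draw[->] (a)--(d); \draw[->] (b)--(e); \draw[->] (c)--(e);
\draw[->] (d)--(f); \draw[->] (e)--(f); \draw[->] (f)--(g);
\end{tikzpicture}
\caption{Dependence of the main statements.}\label{fig}
\end{figure}

\begin{rem}
Several further ingredients are borrowed. The function $\calI$ in
\eqref{eq:marc} is the Marcinkiewicz integral, whose use in strong summability goes
back to~\cite{Marcinkiewicz}. The passage through BMO is Rodin's idea~\cite{Rodin}.
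Grouping the pieces of a kernel by the ratio of their scale to that of a Whitney
cube, and seeking an $L^2$ bound which decays in this ratio, is the method of
Fefferman~\cite{Fefferman} and Christ~\cite{Christ}; it is also used in~\cite{KS}.
Lemma~\ref{lem:curvature} is a weak form of decoupling~\cite{BD}, and its derivation
from the Stein--Tomas theorem is a known observation of Bourgain.
\end{rem}

\begin{rem}
Kim and Seeger allow a general smooth homogeneous distance function in place of
$|\xi|^2$. We treat only the spherical means, and our proofs use the curvature of
the sphere. We do not know whether the exponential growth in \eqref{eq:one-conv} is
optimal when $d\ge2$. Theorem~\ref{thm:p} has no analogue for $d=1$: there
$\lambda(p)p'=-1$, and the integral in \eqref{eq:p-conv} is infinite for
$f(x)=e(x)$ and $T>1$.
\end{rem}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:reduction} states
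the maximal inequality on $\R^d$ and reduces it to two model estimates. The local
supremum estimates, and the model estimate for $p=1$, are proved in
Section~\ref{sec:local}. The model estimate for $p>1$ is proved in
Section~\ref{sec:model}. Section~\ref{sec:completion} returns to the torus.

We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on $d$, on $p$ and on
fixed cutoff functions. Any other dependence is shown by a subscript. We write
$a\simeq b$ if $a\lesssim b\lesssim a$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and maximal functions}

From now on $1\le p<2$ is fixed, $q=p'$ and $\lambda=\lambda(p)$. By
\eqref{eq:critical},
\begin{equation}\label{eq:exponents}
 \lambda+\frac{d+1}2=\frac dp,\qquad
 \lambda+\frac1q=(d-1)\Bigl(\frac1p-\frac12\Bigr)>0.
\end{equation}
We put $\calN=\calN_*$ if $p=1$, and $\calN=\calN_q$ if $p>1$. In both cases $\calN$
is subadditive, and Fatou's lemma gives
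\begin{equation}\label{eq:fatou}
 \calN(u)\le\liminf_{j\to\infty}\calN(u_j)
 \qquad\text{whenever }u_j\to u\text{ almost everywhere.}
\end{equation}
The Fourier transform on $\R^d$ is $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$.
We denote the uncentered Hardy--Littlewood maximal operator by $M$, and set
$M_pf=(M|f|^p)^{1/p}$. Recall that $|k*f|\lesssim\norm{k_0}_1Mf$ whenever $|k|\le k_0$
with $k_0$ radial and nonincreasing.

\subsection{Whitney cubes}\label{subsec:whitney}

Let $f\in L^p(\R^d)$, $\alpha>0$ and $\Omega=\{M_pf>\alpha\}$. This set is open,
$|\Omega|\lesssim\alpha^{-p}\norm f_p^p$, and $|f|\le\alpha$ almost everywhere
outside $\Omega$. Let $\calW$ be a Whitney decomposition of $\Omega$ into disjoint
dyadic cubes $H$, of side length $\ell_H$, such that
\[
 \diam H\le\dist(H,\Omega^c)\le4\diam H;
\]
see~\cite[Chapter~VI]{Stein70}. A fixed dilate of $H$ meets $\Omega^c$, so
\begin{equation}\label{eq:average}
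 \int_H|f|^p\lesssim\alpha^p|H|.
\end{equation}
If $x\notin\Omega$ and $y,y'\in H$, then
\begin{equation}\label{eq:comparable}
 \ell_H\le\diam H\le|x-y|\le2|x-y'|.
\end{equation}
Define
\begin{equation}\label{eq:marc}
 \calI(x)=\sum_{H\in\calW}\ell_H\int_H\frac{dy}{|x-y|^{d+1}},\qquad x\notin\Omega.
\end{equation}
By \eqref{eq:comparable} and Fubini's theorem,
\begin{equation}\label{eq:marc-bound}
 \int_{\Omega^c}\calI(x)\,dx
 \le\sum_{H\in\calW}\ell_H|H|\int_{|z|\ge\ell_H}\frac{dz}{|z|^{d+1}}
 \lesssim|\Omega|.
\end{equation}

\subsection{The Bochner--Riesz kernel}

Let $m(\xi)=(1-|\xi|^2)^\lambda\one_{\{|\xi|<1\}}$. Its inverse Fourier transform is
\[
 K(y)=\pi^{-\lambda}\Gamma(\lambda+1)\,|y|^{-d/2-\lambda}J_{d/2+\lambda}(2\pi|y|).
\]
This function is bounded. The asymptotic expansion of the Bessel function
\cite[Chapter~VIII]{Stein93} and \eqref{eq:exponents} give constants $c_{k,\pm}$
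such that
\begin{equation}\label{eq:kernel}
 K(y)=\sum_{k=0}^d\sum_\pm c_{k,\pm}\,\frac{e(\pm|y|)}{|y|^{d/p+k}}
 +O(|y|^{-d-1}),\qquad|y|\ge1.
\end{equation}
Set $K_t(y)=t^dK(ty)$ and $S_tf=K_t*f$. Since $q>p$, we have $K_t\in L^q(\R^d)$.
Thus $S_tf(x)$ is defined for all $x$ and $t$ when $f\in L^p(\R^d)$, and it depends
continuously on $f\in L^p(\R^d)$.

\section{Reductions and the model estimates}\label{sec:reduction}

Most of the work goes into the Euclidean form of \eqref{eq:one-max} and
\eqref{eq:p-max}.

\begin{prop}\label{prop:euclid}
For every $f\in L^p(\R^d)$ and $\alpha>0$,
\[
 \bigl|\{x\in\R^d:\calN(S_\bullet f(x))>\alpha\}\bigr|
 \lesssim\alpha^{-p}\norm f_p^p.
\]
\end{prop}

In this section we deduce it from two model estimates, one for $p=1$ and one for
$p>1$. The symbols $\Omega$, $\calW$ and $\calI$ have the meaning given in
Section~\ref{subsec:whitney}.

\subsection{Reduction for $p=1$}

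For $L>0$ and $t\in\R$, let
\[
 U_Lf(x,t)=\int_{|x-y|\ge1/L}\frac{e(t|x-y|)}{|x-y|^d}\,f(y)\,dy.
\]

\begin{prop}\label{prop:model-one}
Let $p=1$ and $x\notin\Omega$. For every $L>0$ and every interval $J\subset\R$ of
length $L$,
\[
 \Bigl(\frac1L\int_J|U_Lf(x,t)|^2\,dt\Bigr)^{1/2}
 \lesssim\alpha\,(1+\calI(x))^{1/2}.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:euclid} for $p=1$, assuming
Proposition~\ref{prop:model-one}]
By \eqref{eq:marc-bound}, the set $\Omega\cup\{x\notin\Omega:\calI(x)>1\}$ has
measure $O(\alpha^{-1}\norm f_1)$. It is therefore enough to show that
$\calN_*(S_\bullet f(x))\lesssim\alpha$ for every $x$ outside this set. Fix such an
$x$, and note that $Mf(x)\le\alpha$.

Let $J=[a,a+L]$ with $a\ge L$. For $t\in J$ we have $a\le t\le2a$, so
\eqref{eq:kernel} yields
\[
 K_t(y)=\one_{\{|y|\ge1/a\}}\sum_\pm c_{0,\pm}\frac{e(\pm t|y|)}{|y|^d}
 +O\bigl(a^d(1+a|y|)^{-d-1}\bigr).
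\]
In the region $1/a\le|y|<1/L$ we replace $e(\pm t|y|)$ by $e(\pm a|y|)$. This changes
the kernel by $O(L|y|^{1-d}\one_{\{|y|<1/L\}})$. Both error bounds are radial,
nonincreasing and of integral $O(1)$. Hence
\[
 S_tf(x)=\gamma_J+\sum_\pm c_{0,\pm}U_Lf(x,\pm t)+O(\alpha),\qquad t\in J,
\]
where $\gamma_J$ is independent of $t$, and $\gamma_J=0$ if $a=L$.
Proposition~\ref{prop:model-one}, applied to $J$ and to $-J$, gives
\begin{equation}\label{eq:oscillation}
 \frac1L\int_J|S_tf(x)-\gamma_J|\,dt\lesssim\alpha.
\end{equation}

Taking $a=L=2^{-j}T$ and summing over $j\ge1$, we find
$\calN_1(S_\bullet f(x))\lesssim\alpha$. The oscillation of $S_\bullet f(x)$ on
$[a,a+L]$ is $O(\alpha)$ by \eqref{eq:oscillation} if $a\ge L$. If $a<L$, the interval
lies in $[0,2L]$ and the oscillation is at most $4\calN_1(S_\bullet f(x))$.
\end{proof}

\subsection{Two estimates in the variable $t$}

For the rest of this section let $1<p<2$, so that $2<q<\infty$. For $T\in2^\Z$ put
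\[
 \norm u_{q,T}=\Bigl(\frac1T\int_T^{2T}|u(t)|^q\,dt\Bigr)^{1/q},
 \qquad\text{so that}\qquad
 \calN_q(u)\lesssim\sup_{T\in2^\Z}\norm u_{q,T}.
\]
Fix $\chi\in C_c^\infty((1/2,4))$ with $\chi=1$ on $[1,2]$. Fix also a radial function
$\eta\in C_c^\infty(\{|\xi|<1\})$ with $\eta=1$ for $|\xi|\le1/2$. Let $A_t$ be the
operator with multiplier $m_1(\xi/t)$, where $m_1=(1-\eta)m$. Since $\eta m$ is smooth,
\begin{equation}\label{eq:smooth-part}
 |S_tf-A_tf|\lesssim Mf,
\end{equation}
and the kernel of $A_1$ also has the expansion \eqref{eq:kernel}. Let $P_T$ have the
multiplier $\pi(\xi/T)$, where $\pi\in C_c^\infty(\R^d\setminus\{0\})$ equals $1$ for
$1/4\le|\xi|\le4$.

\begin{lem}\label{lem:l2}
For $h\in L^1\cap L^2(\R^d)$ and $T\in2^\Z$,
\[
 \int_{\R^d}\norm{A_\bullet h(x)}_{q,T}^2\,dx\lesssim\norm{P_Th}_2^2.
\]
\end{lem}

\begin{proof}
By scaling we may take $T=1$. Let $s=1/2-1/q$. The Sobolev embedding
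$H^s(\R)\subset L^q(\R)$ and Plancherel's theorem bound the left side by a constant
times
\[
 \int_{\R^d}\norm{\chi(t)A_th(x)}_{H^s_t}^2\,dx
 =\int_{\R^d}|\widehat h(\xi)|^2\norm{\chi(t)m_1(\xi/t)}_{H^s_t}^2\,d\xi.
\]
The function $t\mapsto\chi(t)m_1(\xi/t)$ vanishes unless $1/4\le|\xi|\le4$. For such
$\xi$ it is the product of $(t-|\xi|)_+^\lambda$ and a function ranging over a bounded
subset of $C_c^\infty(\R)$. Its Fourier transform is therefore
$O((1+|\tau|)^{-1-\lambda})$. Its $H^s$ norm is then bounded, because
$s<\lambda+1/2$ by \eqref{eq:exponents}.
\end{proof}

Waves which have travelled very different distances oscillate at very different
rates in $t$. The next lemma records the resulting orthogonality.

\begin{lem}\label{lem:lp}
Let $T\in2^\Z$. For finitely many $R\in2^\Z$ with $R\ge1/T$, let $\nu_R$ be a finite
complex measure on $[R/2,2R]$, and put
\[
 v_{R,j}(t)=\int(r/R)^je(tr)\,d\nu_R(r),\qquad j=-1,0,1.
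\]
Then
\[
 \Bigl\|\sum_Rv_{R,0}\Bigr\|_{L^q[T,2T]}^2
 \lesssim\sum_R\sum_{j=-1}^1\norm{v_{R,j}}_{L^q[T/2,4T]}^2.
\]
\end{lem}

\begin{proof}
Again take $T=1$. Let $u_R=\chi v_{R,0}$ and
$N_R=\sum_j\norm{v_{R,j}}_{L^q[1/2,4]}$. Differentiation gives
\[
 u_R'=\chi'v_{R,0}+2\pi iR\,\chi v_{R,1},\qquad
 u_R=\frac{(\chi v_{R,-1})'-\chi'v_{R,-1}}{2\pi iR}.
\]
Let $\Delta_\rho$, $\rho=1,2,4,\dots$, be smooth inhomogeneous Littlewood--Paley
projections on $\R$. Using the first identity when $\rho>R$ and the second when
$\rho\le R$, we obtain
\[
 \norm{\Delta_\rho u_R}_q\lesssim\min(R/\rho,\rho/R)\,N_R.
\]
Since $2\le q<\infty$, the Littlewood--Paley inequality and Minkowski's inequality give
$\norm u_q^2\lesssim\sum_\rho\norm{\Delta_\rho u}_q^2$. For $u=\sum_Ru_R$, the right
side is $O(\sum_RN_R^2)$ by Young's inequality for sequences.
\end{proof}

\subsection{Reduction for $1<p<2$}

For a real smooth function $\psi$ supported in $[1/2,2]$ and for $R>0$, define
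\[
 V_R^\psi h(x,t)=R^{-d/p}\int_{\R^d}e(t|y|)\,\psi(|y|/R)\,h(x-y)\,dy.
\]

\begin{prop}\label{prop:model-p}
There is $\eps=\eps(d,p)>0$ with the following property. Let $\ell\in2^\Z$ and
$n\in\{1,2,4,\dots\}$. Suppose that $h\in L^p(\R^d)$ satisfies $\int_P|h|^p\le|P|$ for
every dyadic cube $P$ of side $\ell$. Then
\begin{equation}\label{eq:model-p}
 \int_{\R^d}\Bigl(\int_{1/(2\ell)}^\infty|V_{n\ell}^\psi h(x,t)|^q\,t^{d-1}\,dt
 \Bigr)^{2/q}dx\lesssim n^{-\eps}\norm h_p^p.
\end{equation}
\end{prop}

By complex conjugation, the same bound holds for $V_{n\ell}^\psi h(x,-t)$.

\begin{proof}[Proof of Proposition~\ref{prop:euclid} for $p>1$, assuming
Proposition~\ref{prop:model-p}]
By homogeneity, let $\alpha=1$. By \eqref{eq:fatou}, we may assume that $f$ is bounded
and compactly supported, and then $\Omega$ is bounded. In view of
\eqref{eq:smooth-part} and the bound for $|\Omega|$, our task is to show that
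\begin{equation}\label{eq:target}
 \bigl|\{x\notin\Omega:\sup_{T\in2^\Z}\norm{A_\bullet f(x)}_{q,T}>c\}\bigr|
 \lesssim_c\norm f_p^p,\qquad c>0.
\end{equation}

Let $f_H$ be the mean of $f$ on $H$. For $\ell\in2^\Z$, set
\[
 b_H=(f-f_H)\one_H,\qquad B_\ell=\sum_{\ell_H=\ell}b_H,\qquad
 b=\sum_\ell B_\ell,\qquad g=f-b.
\]
By \eqref{eq:average}, we have $\norm{b_H}_p^p\lesssim|H|$ and
$\norm g_\infty\lesssim1$. Also $\norm g_p\le\norm f_p$. Hence
$\norm g_2^2+\norm b_p^p\lesssim\norm f_p^p$. For each $T$ we split
\[
 f=g+b_T^{<}+b_T^{\ge},\qquad
 b_T^{<}=\sum_{\ell<1/T}B_\ell,\qquad b_T^{\ge}=\sum_{\ell\ge1/T}B_\ell.
\]

\step{Step I: The bounded part.}
Lemma~\ref{lem:l2} gives
\[
 \int\sup_T\norm{A_\bullet g(x)}_{q,T}^2\,dx
 \lesssim\sum_T\norm{P_Tg}_2^2\lesssim\norm g_2^2\lesssim\norm f_p^p.
\]

\step{Step II: Cubes smaller than the wavelength.}
Suppose that $T\ell_H<1$. Since $b_H$ has mean zero and $\norm{b_H}_1\lesssim|H|$,
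\[
 |P_Tb_H(x)|\lesssim T\ell_H\int_HT^d(1+T|x-y|)^{-d-1}\,dy.
\]
Let $\Omega_\ell$ be the union of the Whitney cubes of side $\ell$. Young's inequality
shows that $\norm{P_TB_\ell}_2\lesssim T\ell\,|\Omega_\ell|^{1/2}$ for $T\ell<1$. By
Lemma~\ref{lem:l2},
\[
 \int\sup_T\norm{A_\bullet b_T^<(x)}_{q,T}^2\,dx
 \lesssim\sum_T\Bigl(\sum_{\ell<1/T}T\ell\,|\Omega_\ell|^{1/2}\Bigr)^2
 \lesssim\sum_\ell|\Omega_\ell|\lesssim\norm f_p^p.
\]

\step{Step III: Cubes larger than the wavelength.}
Choose a real smooth $\psi$ supported in $[1/2,2]$ with
$\sum_{R\in2^\Z}\psi(r/R)=1$ for $r>0$, and let $\psi_k(r)=r^{-d/p-k}\psi(r)$. Fix
$x\notin\Omega$ and $t\in[T,2T]$. If $y\in\Omega_\ell$ and $\ell\ge1/T$, then
$|x-y|\ge\ell\ge1/t$ by \eqref{eq:comparable}. So the expansion \eqref{eq:kernel}
applies to the kernel of $A_t$ at $x-y$. Moreover, $\psi(|x-y|/R)=0$ unless $R=n\ell$
with $n\in\{1,2,4,\dots\}$. As $d-d/p=d/q$, we obtain
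\[
 A_tb_T^{\ge}(x)=\sum_{k=0}^d\sum_\pm c_{k,\pm}\,t^{d/q}\Bigl(\frac Tt\Bigr)^k
 \sum_n\sum_{\ell\ge1/T}(Tn\ell)^{-k}\,V_{n\ell}^{\psi_k}B_\ell(x,\pm t)+O(Mb(x)).
\]
All these sums are finite, since $\Omega$ is bounded.

Fix $k$, $n$ and the sign. We apply Lemma~\ref{lem:lp}, or its complex conjugate, to
the sum over $\ell$. Here $R=n\ell$, and $\nu_R$ is the image under $y\mapsto|y|$ of
the measure
\[
 (TR)^{-k}R^{-d/p}\,\psi_k(|y|/R)\,B_\ell(x-y)\,dy.
\]
Then $v_{R,j}=(TR)^{-k}V_R^{\psi_{k-j}}B_\ell(x,\cdot)$, and $(TR)^{-k}\le1$. Also
$[T/2,4T]\subset[1/(2\ell),\infty)$. It follows that
\[
 \sup_T\norm{A_\bullet b_T^{\ge}(x)}_{q,T}\lesssim Mb(x)+\sum_nG_n(x),
 \qquad x\notin\Omega,
\]
where
\[
 G_n(x)^2=\sum_{k=-1}^{d+1}\sum_\pm\sum_{\ell\in2^\Z}
 \Bigl(\int_{1/(2\ell)}^\infty|V_{n\ell}^{\psi_k}B_\ell(x,\pm t)|^q\,t^{d-1}\,dt
 \Bigr)^{2/q}.
\]
A fixed multiple of $B_\ell$ satisfies the hypothesis of
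Proposition~\ref{prop:model-p}. Therefore
\[
 \norm{G_n}_2^2\lesssim n^{-\eps}\sum_\ell\norm{B_\ell}_p^p
 \lesssim n^{-\eps}\norm f_p^p.
\]
Since $n$ runs over powers of two, $\norm{\sum_nG_n}_2^2\lesssim\norm f_p^p$. We also
have $\norm{Mb}_p^p\lesssim\norm f_p^p$.

The three steps and Chebyshev's inequality give \eqref{eq:target}.
\end{proof}

\section{The local estimates for wave sums}\label{sec:local}

\subsection{Local suprema on Whitney cubes}

Fix $x\notin\Omega$ and an interval $J\subset\R$ of length $L$. For a function $c$ with
$L^{-1}\int_J|c|^2\le1$, define
\[
 \Phi(r)=\frac1L\int_Jc(t)e(tr)\,dt,\qquad
 \Psi(y)=\frac{\Phi(|x-y|)}{|x-y|^d}\,\one_{\{|x-y|\ge1/L\}}.
\]
The wave sum $\Psi$ is dual to $U_L$, in the sense that
\begin{equation}\label{eq:pairing}
 \frac1L\int_Jc(t)\,U_Lf(x,t)\,dt=\int_{\R^d}f\,\Psi.
\end{equation}

\begin{prop}[Local supremum estimate]\label{prop:local}
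Uniformly in $J$ and $c$, we have $\norm\Psi_1\lesssim1$ and
\begin{equation}\label{eq:local}
 \sum_{H\in\calW}|H|\,\norm\Psi_{L^\infty(H)}\lesssim(1+\calI(x))^{1/2}.
\end{equation}
\end{prop}

For $j\ge1$, write
\[
 r_j=j/L,\qquad
 E_j=\{y:r_j\le|x-y|<r_{j+1}\},\qquad
 \Phi_j=\sup_{[r_j,r_{j+1}]}|\Phi|.
\]
Then $\Psi$ is supported in the union of the shells $E_j$, and
\begin{equation}\label{eq:shell}
 |\Psi|\le r_j^{-d}\Phi_j\quad\text{on }E_j.
\end{equation}
We separate the analytic and the geometric part of the proof.

\begin{lem}\label{lem:pp}
We have $\sum_{j\ge1}\Phi_j^2\lesssim1$.
\end{lem}

\begin{proof}
Pick $a\in J$ and let $F(r)=e(-ar)\Phi(r)$. By Plancherel's theorem,
$\norm F_2^2\le1/L$ and $\norm{F'}_2\le2\pi L\norm F_2$. On the other hand,
\[
 \Phi_j^2\le L\int_{r_j}^{r_{j+1}}|F|^2+2\int_{r_j}^{r_{j+1}}|F||F'|.
\]
The sum of the right sides over $j$ is at most $1+4\pi$.
\end{proof}

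\begin{lem}\label{lem:packing}
Let $\calW_j$, $j\ge1$, be pairwise disjoint subfamilies of $\calW$ such that every
cube of $\calW_j$ meets $E_j$. Then
\[
 \sum_{j\ge1}\Bigl(r_j^{-d}\sum_{H\in\calW_j}|H|\Bigr)^2\lesssim1+\calI(x).
\]
\end{lem}

\begin{proof}
Let $H\in\calW_j$. Since $r_{j+1}\le2r_j$, \eqref{eq:comparable} shows that
$\diam H\le2r_j$ and
\begin{equation}\label{eq:distance}
 r_j/2\le|x-y|\le4r_j,\qquad y\in H.
\end{equation}
The cubes $H'\in\calW_j$ with $\ell_{H'}\le\ell_H$ are disjoint and lie within distance
$\diam H$ of $E_j$. Their total volume is therefore $O(r_j^{d-1}(\ell_H+L^{-1}))$.
Expanding the square and ordering each pair of cubes by size, we get
\[
 \Bigl(r_j^{-d}\sum_{H\in\calW_j}|H|\Bigr)^2
 \le2r_j^{-2d}\sum_{H\in\calW_j}|H|
   \sum_{\substack{H'\in\calW_j\\ \ell_{H'}\le\ell_H}}|H'|
 \lesssim\sum_{H\in\calW_j}\frac{(\ell_H+L^{-1})|H|}{r_j^{d+1}}.
\]
Each cube occurs for at most one $j$. By \eqref{eq:distance}, the sum over $j$ is
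bounded by a constant times
\[
 \calI(x)+\frac1L\int_{|x-y|\ge1/(2L)}\frac{dy}{|x-y|^{d+1}}
 \lesssim\calI(x)+1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We have $|E_j|\lesssim r_j^d/j$. By \eqref{eq:shell} and Lemma~\ref{lem:pp},
$\norm\Psi_1\lesssim\sum_j\Phi_j/j\lesssim1$.

A cube which meets no shell contributes nothing to \eqref{eq:local}. Any other cube
$H$ meets finitely many shells. Among them choose one, $E_j$, for which
$r_j^{-d}\Phi_j$ is largest, and place $H$ in $\calW_j$. Then \eqref{eq:shell} gives
\[
 \sum_{H\in\calW}|H|\,\norm\Psi_{L^\infty(H)}
 \le\sum_{j\ge1}\Phi_j\cdot r_j^{-d}\sum_{H\in\calW_j}|H|.
\]
Now apply the Cauchy--Schwarz inequality and Lemmas~\ref{lem:pp}
and~\ref{lem:packing}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model-one}]
By \eqref{eq:average} with $p=1$ and Proposition~\ref{prop:local},
\[
 \Bigl|\int f\,\Psi\Bigr|
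 \le\alpha\norm\Psi_1+\sum_{H\in\calW}\norm f_{L^1(H)}\norm\Psi_{L^\infty(H)}
 \lesssim\alpha(1+\calI(x))^{1/2}.
\]
In view of \eqref{eq:pairing}, it remains to take the supremum over $c$.
\end{proof}

This finishes the case $p=1$ of Proposition~\ref{prop:euclid}.

\subsection{Waves in narrow cones and their $L^2$ bound}\label{subsec:cones}

From here to the end of Section~\ref{sec:model}, let $1<p<2$. Fix $\psi$ and $n$ as in
Proposition~\ref{prop:model-p}, and write $V=V_1^\psi$. Let $\mu$ be the measure
$t^{d-1}\,dx\,dt$ on $\R^d\times[n/2,\infty)$. Let $\delta\in2^\Z$ satisfy
\begin{equation}\label{eq:delta}
 n^{-1/4}\le\delta\le1.
\end{equation}

Choose a maximal $\delta/10$-separated subset $\Theta$ of the unit sphere, so that
$\#\Theta\simeq\delta^{1-d}$. Let $(\beta_\theta)_{\theta\in\Theta}$ be a smooth
partition of unity on the sphere such that $\beta_\theta$ is supported within distance
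$\delta/5$ of $\theta$ and has derivatives of order $k$ of size $O_k(\delta^{-k})$. Put
\[
 a_\theta(y)=\psi(|y|)\,\beta_\theta(y/|y|),\qquad
 V_\theta h(x,t)=\int e(t|y|)\,a_\theta(y)\,h(x-y)\,dy.
\]
Then $V=\sum_\theta V_\theta$. For fixed $t$, the operator $V_\theta$ has the multiplier
\[
 m_\theta(\xi,t)=\int e(t|y|-\xi\cdot y)\,a_\theta(y)\,dy.
\]

\begin{lem}\label{lem:multiplier}
If $t\ge n/2$ and $|\xi-t\theta|\ge\delta t/2$, then for every $N$,
\begin{equation}\label{eq:nonstationary}
 |m_\theta(\xi,t)|\lesssim_N(t+|\xi|)^{-N}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:cone-l2}
 \sum_{\theta\in\Theta}\norm{V_\theta h}_{L^2(\mu)}^2\lesssim\norm h_2^2.
\end{equation}
\end{lem}

\begin{proof}
Let $D=|\xi-t\theta|\ge\delta t/2$. On the support of $a_\theta$, the gradient
$ty/|y|-\xi$ of the phase has length at least $D-\delta t/5\ge D/2$. Its derivatives of
order $k\ge1$ are $O_k(t)=O_k(D\delta^{-k})$, and those of $a_\theta$ are
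$O_k(\delta^{-k})$. Repeated integration by parts gives
$|m_\theta(\xi,t)|\lesssim_N(\delta D)^{-N}$. By \eqref{eq:delta} we have
$\delta\gtrsim t^{-1/4}$. Hence $D\gtrsim t^{3/4}\gtrsim1$ and
$\delta\gtrsim D^{-1/3}$. It follows that $t+|\xi|\lesssim D^{4/3}$ and
\[
 \delta D\gtrsim D^{2/3}\gtrsim(t+|\xi|)^{1/2}.
\]
This proves \eqref{eq:nonstationary}.

By Plancherel's theorem in $x$, \eqref{eq:cone-l2} follows from
\begin{equation}\label{eq:symbol-sum}
 \sum_{\theta\in\Theta}\int_{n/2}^\infty|m_\theta(\xi,t)|^2\,t^{d-1}\,dt\lesssim1,
 \qquad\xi\in\R^d.
\end{equation}
Since $\#\Theta\lesssim t^d$, the pairs $(\theta,t)$ with $|\xi-t\theta|\ge\delta t/2$
contribute $O(1)$ by \eqref{eq:nonstationary}. For the other pairs we have
$t\simeq|\xi|$ and $|\theta-\xi/|\xi||\lesssim\delta$. So only $O(1)$ values of $\theta$
occur for a given $\xi$. In polar coordinates,
\[
 m_\theta(\xi,t)=\int e(tr)\,\psi(r)\,r^{d-1}\,
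 \widehat{\beta_\theta\,d\sigma}(r\xi)\,dr,
\]
where $\sigma$ is surface measure. Stationary phase \cite[Chapter~VIII]{Stein93},
applied after parabolic rescaling of the cap to unit size, gives
\[
 |\widehat{\beta_\theta\,d\sigma}(z)|
 \lesssim\delta^{d-1}(\delta^2|z|)^{-(d-1)/2}=|z|^{-(d-1)/2}.
\]
Plancherel's theorem in $t$ now shows that
$\int_\R|m_\theta(\xi,t)|^2\,dt\lesssim|\xi|^{1-d}$. As $t^{d-1}\simeq|\xi|^{d-1}$ for
the pairs in question, \eqref{eq:symbol-sum} follows.
\end{proof}

\subsection{Local suprema for cones}

Let $\mathcal P$ be the family of dyadic cubes of side $\delta$.

\begin{prop}\label{prop:directional}
For $h\in L^p(\R^d)$,
\begin{equation}\label{eq:directional}
 \Bigl(\sum_{\theta\in\Theta}\norm{V_\theta h}_{L^q(\mu)}^q\Bigr)^{1/q}
 \lesssim\delta^{-(1-2/q)}
 \Bigl(\sum_{P\in\mathcal P}\norm h_{L^p(P)}^q\Bigr)^{1/q}.
\end{equation}
\end{prop}

\begin{proof}
Let $c=(c_\theta)_{\theta\in\Theta}$ be bounded, compactly supported functions of
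$(x,t)$, and write $\norm c_r^r=\sum_\theta\norm{c_\theta}_{L^r(\mu)}^r$. The dual wave
sum is now
\[
 \Psi_c(y)=\sum_{\theta\in\Theta}\int c_\theta(x,t)\,e(t|x-y|)\,a_\theta(x-y)\,d\mu(x,t).
\]
It satisfies $\sum_\theta\int c_\theta\,V_\theta h\,d\mu=\int h\,\Psi_c$.

For fixed $x$ and $\theta$, the set $x-\supp a_\theta$ lies in a tube of length $O(1)$
and width $O(\delta)$. It therefore meets $O(\delta^{-1})$ cubes of $\mathcal P$. This
gives the local supremum estimate
\[
 \sum_{P\in\mathcal P}\norm{\Psi_c}_{L^\infty(P)}\lesssim\delta^{-1}\norm c_1.
\]
The dual form of \eqref{eq:cone-l2} is
\[
 \Bigl(\sum_{P\in\mathcal P}\norm{\Psi_c}_{L^2(P)}^2\Bigr)^{1/2}\lesssim\norm c_2.
\]
We apply the Riesz--Thorin theorem for mixed norms~\cite{BP} to the linear map
$c\mapsto\Psi_c$, giving the first bound the weight $2/p-1=1-2/q$. The result is
\[
 \Bigl(\sum_{P\in\mathcal P}\norm{\Psi_c}_{L^q(P)}^p\Bigr)^{1/p}
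 \lesssim\delta^{-(1-2/q)}\norm c_p.
\]
H\"older's inequality on each $P$, and then in the sum over $P$, yields
\[
 \Bigl|\int h\,\Psi_c\Bigr|\lesssim\delta^{-(1-2/q)}\norm c_p
 \Bigl(\sum_{P\in\mathcal P}\norm h_{L^p(P)}^q\Bigr)^{1/q}.
\]
By duality, this is \eqref{eq:directional}.
\end{proof}

\section{Proof of the model estimate}\label{sec:model}

\subsection{Adding up the cones}

Fix $\gamma\in C_c^\infty(\{|\xi|<1\})$ with $\gamma=1$ for $|\xi|\le1/2$. Let
$\Gamma_{\theta,t}$ be the operator with multiplier
$\gamma((\xi-t\theta)/(\delta t))$. These operators are uniformly bounded on every
$L^r(\R^d)$, $1\le r\le\infty$.

\begin{lem}\label{lem:curvature}
There is $\kappa=\kappa(d,q)>0$ such that, for all $t>0$ and all $v_\theta\in L^q(\R^d)$,
\begin{equation}\label{eq:curvature}
 \Bigl\|\sum_{\theta\in\Theta}\Gamma_{\theta,t}v_\theta\Bigr\|_q
 \lesssim\delta^{\kappa-(d-1)(1-2/q)}
 \Bigl(\sum_{\theta\in\Theta}\norm{v_\theta}_q^q\Bigr)^{1/q}.
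\end{equation}
\end{lem}

\begin{proof}
By scaling, let $t=1$. We may assume that $\delta\le1/4$, since otherwise
$\#\Theta\lesssim1$. With $\kappa=0$, the inequality holds for the exponent $2$ by
Plancherel's theorem, and for the exponent $\infty$ by the triangle inequality. By
interpolation, it suffices to obtain some $\kappa>0$ for the single exponent
$q_0=2(d+1)/(d-1)$. Note that $1/2-1/q_0=1/(d+1)$.

The Stein--Tomas theorem \cite[Chapter~IX]{Stein93} states that
$\|\widehat{F\,d\sigma}\|_{q_0}\lesssim\norm F_{L^2(\sigma)}$. By polar coordinates and
the Cauchy--Schwarz inequality in the radius, it implies
\begin{equation}\label{eq:st}
 \norm u_{q_0}\lesssim\delta^{1/2}\norm u_2
 \qquad\text{if }\supp\widehat u\subset\{\xi:||\xi|-1|\le2\delta\}.
\end{equation}

Partition $\R^d$ into cubes $B$ of side $1/\delta$. Let $\phi_B$ be the corresponding
translates of $\phi(\delta\,\cdot)$, where $\phi$ is a fixed Schwartz function chosen so
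that $|\phi_B|\ge1$ on $B$ and $\supp\widehat{\phi_B}\subset\{|\xi|\le\delta\}$. Put
$u_\theta=\Gamma_{\theta,1}v_\theta$. The Fourier transform of $\phi_Bu_\theta$ is
supported in the ball of radius $2\delta$ about $\theta$, and these balls have bounded
overlap. By \eqref{eq:st}, Plancherel's theorem, and H\"older's inequality in $x$ and
$\theta$,
\begin{align*}
 \Bigl\|\sum_\theta u_\theta\Bigr\|_{L^{q_0}(B)}
 &\lesssim\delta^{1/2}\Bigl(\sum_\theta\int|u_\theta|^2|\phi_B|^2\Bigr)^{1/2}\\
 &\lesssim\delta^{1/2}\bigl(\delta^{-d}\delta^{1-d}\bigr)^{1/(d+1)}
 \Bigl(\sum_\theta\int|u_\theta|^{q_0}|\phi_B|^2\Bigr)^{1/q_0}.
\end{align*}
Raise this to the power $q_0$ and sum over $B$, using $\sum_B|\phi_B|^2\lesssim1$. We
obtain \eqref{eq:curvature} for the exponent $q_0$, with
\[
 \kappa=\frac12-\frac{2d-1}{d+1}+\frac{2(d-1)}{d+1}=\frac{d-1}{2(d+1)}>0.\qedhere
\]
\end{proof}

\subsection{The gain in the ratio of scales}

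\begin{proof}[Proof of Proposition~\ref{prop:model-p}]
We argue in three steps.

\step{Step I: Scaling and localization.}
Let $R=n\ell$ and $\widetilde h=h(R\,\cdot)$. Then
$V_R^\psi h(x,t)=R^{d/q}\,V\widetilde h(x/R,Rt)$. Each side of \eqref{eq:model-p} is
thus $R^d$ times the corresponding quantity for $\widetilde h$, and we may assume that
$R=1$ and $\ell=1/n$.

As $Q$ runs over the dyadic unit cubes, the spatial supports of the functions
$V(h\one_Q)$ have bounded overlap. So we may also assume that $h$ is supported in one
such cube. Then $\norm h_p\le1$, and $Vh$ is supported in $x$ in a set of measure
$O(1)$. By H\"older's inequality in $x$, it is enough to prove
\begin{equation}\label{eq:unit}
 \norm{Vh}_{L^q(\mu)}^2\lesssim n^{-\eps}\norm h_p^p.
\end{equation}

\step{Step II: Two bounds for $Vh$.}
First take $\delta=1$ in Proposition~\ref{prop:directional}. Since
$\#\Theta\lesssim1$, this gives
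\begin{equation}\label{eq:first}
 \norm{Vh}_{L^q(\mu)}\lesssim\norm h_p.
\end{equation}

Next take the smallest $\delta\in2^\Z$ allowed by \eqref{eq:delta}, so that
$\delta<2n^{-1/4}$. For each $t\ge n/2$, write
\[
 Vh(\cdot,t)=\sum_{\theta\in\Theta}\Gamma_{\theta,t}V_\theta h(\cdot,t)+\mathcal E_th.
\]
By \eqref{eq:nonstationary} and $\#\Theta\lesssim t^d$, the multiplier of
$\mathcal E_t$ has $L^1$ and $L^\infty$ norms $O_N(t^{-N})$. Hence $\mathcal E_t$ has
norm $O_N(t^{-N})$ from $L^1$ to $L^\infty$ and from $L^2$ to $L^2$, and therefore from
$L^p$ to $L^q$. Its contribution to $\norm{Vh}_{L^q(\mu)}$ is $O(n^{-1})$.

For the main term, apply Lemma~\ref{lem:curvature} for each $t$, integrate in $t$, and
use Proposition~\ref{prop:directional}. This gives
\[
 \norm{Vh}_{L^q(\mu)}\lesssim n^{-1}+\delta^{\kappa-d(1-2/q)}
 \Bigl(\sum_{P\in\mathcal P}\norm h_{L^p(P)}^q\Bigr)^{1/q}.
\]
Since $\delta\ge1/n=\ell$, every $P\in\mathcal P$ is a union of dyadic cubes of side
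$\ell$. The hypothesis on $h$ then gives $\norm h_{L^p(P)}\le\delta^{d/p}$. At most
$\delta^{-d}$ of these norms are nonzero. Because $1/p-1/q=1-2/q$, the last factor in
the display is at most $\delta^{d(1-2/q)}$. Hence
\begin{equation}\label{eq:second}
 \norm{Vh}_{L^q(\mu)}\lesssim n^{-1}+\delta^\kappa\lesssim n^{-\kappa_1},
 \qquad\kappa_1=\min(1,\kappa/4).
\end{equation}

\step{Step III: Conclusion.}
Raise \eqref{eq:first} to the power $p$ and \eqref{eq:second} to the power $2-p$, and
multiply. This proves \eqref{eq:unit} with $\eps=(2-p)\kappa_1>0$.
\end{proof}

Proposition~\ref{prop:euclid} is now established for all $1\le p<2$.

\section{Completion of the proof}\label{sec:completion}

\subsection{Transference to the torus}

The argument is of a standard kind; compare~\cite{KT}. We give it in full because the
multiplier $m$ is unbounded when $\lambda<0$.

\begin{proof}[Proof of \eqref{eq:one-max} and \eqref{eq:p-max}]
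Suppose first that $f$ is a trigonometric polynomial. Choose a Schwartz function $\phi$
with $\widehat\phi$ compactly supported and $|\phi|\ge1$ on the unit ball. For $s>0$,
$x\in\T^d$ and $z\in\R^d$, let
\[
 u_s(x,z;t)=\sum_k\widehat f(k)\,e(k\cdot x)
 \int m\Bigl(\frac{k+s\zeta}t\Bigr)\widehat\phi(\zeta)\,e(z\cdot\zeta)\,d\zeta.
\]
For the Schwartz function $F_{x,s}(y)=f(x+y)\phi(sy)$ we have
$S_tF_{x,s}(y)=u_s(x+y,sy;t)$. Apply Proposition~\ref{prop:euclid} to $F_{x,s}$ and
integrate over $x\in\T^d$. After the change of variables $(x,y)\mapsto(x+y,sy)$, a
factor $s^{-d}$ cancels from both sides, and
\[
 \bigl|\{(x,z)\in\T^d\times\R^d:\calN(u_s(x,z;\cdot))>\alpha\}\bigr|
 \lesssim\alpha^{-p}\norm f_{L^p(\T^d)}^p.
\]
As $s\to0$, we have $u_s(x,z;t)\to\phi(z)\calR_t^\lambda f(x)$ for all $t$ other than
the finitely many numbers $|k|$ with $\widehat f(k)\ne0$. By \eqref{eq:fatou} and
Fatou's lemma, the same bound holds for the set where
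$|\phi(z)|\,\calN(\calR^\lambda_\bullet f(x))>\alpha$. Restricting to $|z|\le1$ gives
the required inequality for $f$.

A general $f\in L^p(\T^d)$ is the limit in $L^p$ of trigonometric polynomials $f_j$.
Then $\calR_t^\lambda f_j(x)\to\calR_t^\lambda f(x)$ for all $x$ and $t$, and we apply
\eqref{eq:fatou} and Fatou's lemma once more.
\end{proof}

\subsection{From the maximal inequalities to Theorems~\ref{thm:one} and~\ref{thm:p}}

\begin{proof}[Proof of \eqref{eq:one-conv} and \eqref{eq:p-conv}]
Choose trigonometric polynomials $f_j$ with $\norm{f-f_j}_p\le4^{-j}$. For fixed $x$,
write $\calR_t^\lambda f(x)-f(x)=u_j(t)+v_j(t)$, where
\[
 u_j(t)=\calR_t^\lambda(f-f_j)(x)-(f-f_j)(x),\qquad
 v_j(t)=\calR_t^\lambda f_j(x)-f_j(x).
\]
By the maximal inequalities and Chebyshev's inequality, the set of $x$ with
$\calN(u_j)>2^{-j}$ has measure $O(2^{-j})$. The Borel--Cantelli lemma shows that
$\calN(u_j)\to0$ for almost every $x$. Fix such a point. For each $j$ we have
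$v_j(t)\to0$ as $t\to\infty$.

\smallskip
\noindent$\bullet$ \textsf{Case 1: $1<p<2$.}
Since $\lambda q>-1$ by \eqref{eq:exponents}, $|v_j|^q$ is integrable on bounded
intervals. So $v_j$ converges $q$-strongly to $0$, and
\[
 \limsup_{T\to\infty}
 \Bigl(\frac1T\int_0^T|\calR_t^\lambda f(x)-f(x)|^q\,dt\Bigr)^{1/q}\le\calN_q(u_j).
\]
Letting $j\to\infty$ proves \eqref{eq:p-conv}.

\smallskip
\noindent$\bullet$ \textsf{Case 2: $p=1$.}
By the John--Nirenberg inequality \cite[Chapter~IV]{Stein93}, there are absolute
constants $c_0,C_0>0$ such that
\[
 \sup_{T>0}\frac1T\int_0^T\bigl(e^{|u(t)|}-1\bigr)\,dt\le C_0
 \qquad\text{whenever }\calN_*(u)\le c_0.
\]
Let $A>0$ and $0<\tau<1$, and take $j$ so large that $2A\,\calN_*(u_j)\le\tau c_0$. The
function $s\mapsto e^s-1$ is convex and vanishes at $0$, so
\[
 e^{A|u_j+v_j|}-1
 \le\frac\tau2\bigl(e^{2A|u_j|/\tau}-1\bigr)+\frac12\bigl(e^{2A|v_j|}-1\bigr).
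\]
The mean of the first term on $(0,T)$ is at most $C_0\tau$. Since $\lambda>0$, the
function $v_j$ is bounded, and the mean of the second term tends to $0$ as
$T\to\infty$. The upper limit of the means in \eqref{eq:one-conv} is therefore at most
$C_0\tau$. As $\tau$ is arbitrary, \eqref{eq:one-conv} follows, and both theorems are
proved.
\end{proof}

\end{document}
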